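\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{assume}[thm]{Assumption}
\newtheorem{ex}[thm]{Example}
\newtheorem{facts}[thm]{Facts}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
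\newcommand{\cI}{\mathcal{I}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\be}{\begin{enumerate}[(1)]}
\newcommand{\ee}{\end{enumerate}}

\begin{document}
\title{Continuous tensor products of {\rm II}$_1$-factors and black noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a separable II$_1$-factor carries a nontrivial extendable $E_0$-semigroup if and only if it is McDuff, and that the Arveson types which occur are exactly I$_\infty$ and II$_n$ for $0\leq n\leq\infty$.
We classify the continuous tensor products of type I by semifinite von Neumann algebras with a trace.
As a corollary, the hyperfinite II$_1$-factor has a continuum of $E_0$-semigroups, no two of which are cocycle conjugate.
The commutative part of our type II$_0$ construction is an isometry invariant black noise over $\R^d$, for every $d\geq 1$.

The chaos decomposition we use resembles the decomposition of tensor powers along a distinguished central vector, which Jones and Penneys used to study infinite index subfactors.
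\end{abstract}

\section{Introduction}

\subsection{Type I vs.\ type {\rm II}$_1$}

In \cite{Pow}, Powers began the study of $E_0$-semigroups, the continuous semigroups $(\alpha_t)_{t\geq0}$ of unital endomorphisms of a factor.
He considered two cases: $B(H)$ and the hyperfinite II$_1$-factor $R$.
For $B(H)$, Arveson showed that the cocycle conjugacy class of $\alpha$ is determined by a continuous tensor product of Hilbert spaces, its product system \cite{Arv}.
Product systems are sorted into types I$_n$, II$_n$, and III, and those of type I are Fock spaces, classified by their index $n$.

Much less is known for II$_1$-factors.
The basic examples are the Clifford and even Clifford flows on $R$ and the free flows on $L(\mathbb{F}_\infty)$ \cite{Pow,Ale}.
Margetts and Srinivasan showed that the Clifford flows give infinitely many cocycle conjugacy classes, and that all three families have coupling index zero \cite{MS13}.
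They later found uncountable families on the hyperfinite II$_\infty$-factor and on factors of type III \cite{MS17}.
To our knowledge, only countably many classes of proper $E_0$-semigroups of $R$ have been distinguished.

\subsection{Extendable semigroups}

An $E_0$-semigroup of $M$ is called extendable if it extends to $B(L^2(M))$ compatibly with both the left and the right actions of $M$ \cite{ABS,BISS}.
In this case it has a product system, and hence a type.
For a II$_1$-factor, extendability means that each subfactor $\alpha_t(M)\subset M$ splits off as a tensor factor, so the relative commutants form a continuous tensor product of II$_1$-factors.

The Clifford and free flows are not extendable \cite{BISS,MS13}.
Bikram and Markiewicz showed that extendable semigroups of types I, II, and III all exist on properly infinite factors \cite{BM}.
These articles leave the finite case open.

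\begin{quest}\label{quest:Main}
Does any {\rm II}$_1$-factor have an extendable $E_0$-semigroup which does not consist of automorphisms? If so, which factors and which types occur?
\end{quest}

We give a complete answer.

\begin{thm}\label{thm:Main}
A separable {\rm II}$_1$-factor has a nontrivial extendable $E_0$-semigroup if and only if it is McDuff.
On every such factor, the types of these semigroups are exactly {\rm I}$_\infty$ and {\rm II}$_n$ for $0\leq n\leq \infty$, and those of type {\rm I}$_\infty$ include a continuum of cocycle conjugacy classes.
\end{thm}

\subsection{Dotted strands and Poisson algebras}

In \cite{JP}, Jones and Penneys observed that a central unit vector in a bimodule $H$ splits it as the trivial bimodule plus a complement $K$, so that
$$
H^{\otimes r}\cong\bigoplus_{j=0}^r \binom{r}{j}K^{\otimes j}.
$$
They draw a broken strand for the trivial summand and a dotted strand for $K$.
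This decomposition needs no finiteness of the index.
A similar one appears for the infinite index subfactors $\alpha_t(M)\subset M$, whose central vectors form the product system.
We decompose these spaces of central vectors over the scalars, with one strand for each interval of a partition of time, and then we refine the partition.

There is a simple way to see what the examples should be.
Put a copy of $\C\oplus N$ at each of $r$ sites, and give the second summand the trace $\Tr/r$.
As $r\to\infty$, the binomial weights of the dotted strands become Poisson weights, and we get a Poisson process whose points are marked by $N$.
When $\Tr(1)<\infty$, the positions of the points are central.
When $N$ is properly infinite, the center disappears, and translation gives an extendable semigroup $\sigma^N$ of a II$_1$-factor, which we call a Poisson flow.

In the other direction, the vectors which have exactly one dotted strand for every partition form the first chaos.
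We show that in type I, this space remembers both $N$ and its trace.
Write $A_t=\alpha_t(M)'\cap M$ and $A_\infty=\bigvee_t A_t$.

\begin{thm}\label{thm:TypeI}
Let $\alpha$ be a nontrivial extendable $E_0$-semigroup of type {\rm I} on a separable {\rm II}$_1$-factor.
Then $\alpha|_{A_\infty}$ is conjugate to the Poisson flow over a properly infinite von Neumann algebra $N$ with a normal, faithful, semifinite trace $\Tr$.
The pair $(N,\Tr)$ is unique up to isomorphism, and it is a cocycle conjugacy invariant of $\alpha$.
Every such pair with separable predual occurs, and two Poisson flows are cocycle conjugate if and only if their pairs are isomorphic.
\end{thm}

The Poisson algebras themselves are not new.
They are factorizable representations in the sense of Araki \cite{Ara}.
For $N=B(\ell^2)$ they come from Voiculescu's characters of $U(\infty)$ \cite{Voi}, and Chen and Junge studied them for general $N$ \cite{CJ}.
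Our separation of a Gaussian part from a jump part is a tracial form of the decomposition of It\^o algebras in \cite{Bel}.
The rigidity in Theorem \ref{thm:TypeI} may be compared with two-sided discrete time, where Nicoara and Popa recently showed that entropy classifies the Connes-St{\o}rmer shifts \cite{NP}.

\subsection{Black noise}

For type II$_0$, we need a continuous tensor product with no first chaos.
In probability, such an object is called a black noise.
Tsirelson and Vershik constructed the first one over $\R$ \cite{TV}.
Over $\R^2$, examples come from critical percolation \cite{SS}, the Brownian web \cite{EF}, and the directed landscape \cite{HP}.
The critical stochastic heat flow, which has two space variables and one time variable, is a black noise in time \cite{GT}.
The following question goes back to Tsirelson \cite{Tsi} (see also \cite{EF}), and we know of no earlier construction which works in all dimensions.

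\begin{quest}
Is there a black noise over $\R^d$ for every $d$?
\end{quest}

\begin{thm}\label{thm:Black}
For every $d\geq1$, there is a black noise over $\R^d$ which is invariant under all isometries.
There is also such a noise all of whose local algebras are isomorphic to $R$.
\end{thm}

As in \cite{TV}, we take a limit of systems at smaller and smaller scales.
Our systems are Poisson processes with matrix marks.
Each is embedded in the next by conjugating the mark of every point by a matrix which depends on the distance to its nearest neighbor.
This preserves the trace exactly, but it moves almost all of the first chaos to diagrams with at least two dotted strands.
The range of each embedding is far smaller than the spacing of the points being embedded, so a fixed hyperplane rarely interferes with it.
This is why the dimension plays no role.

\subsection{Examples}

The algebras $B(\ell^2)$ with traces $\gamma\Tr$, for $\gamma>0$, give a continuum of Poisson flows on $R$ which all have the same product system (Example \ref{ex:Continuum}).
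The hyperfinite II$_\infty$-factor gives a flow on $R$ which is conjugate to all of its time changes (Example \ref{ex:SelfSimilar}).

\subsection{Outline}

Section \ref{sec:Background} contains background on $E_0$-semigroups, noises, and Fock space.
We construct the Poisson flows in Section \ref{sec:Poisson}, and we prove Theorem \ref{thm:TypeI} in Section \ref{sec:TypeI}.
In Section \ref{sec:Twisted}, we construct noises with a prescribed first chaos, and we prove Theorem \ref{thm:Black}.
We finish the proof of Theorem \ref{thm:Main} in Section \ref{sec:McDuff}.

\subsection{Future research}

Our black noises depend on rapidly varying sequences of parameters, and it would be interesting to know when two of them are isomorphic.
They are not built to be scale invariant, and we do not address whether scale invariant black noises exist in all dimensions.

\section{Semigroups, noises, and dotted strands}\label{sec:Background}

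In this section, we fix our conventions and recall the results we will use.

\begin{nota}
All von Neumann algebras have separable predual, and inner products are linear on the left.
Tensor products of tracial algebras carry the product trace.
We write $E_B$ for the trace-preserving conditional expectation onto $B$, extended to $L^2$.
\end{nota}

\subsection{Extendable $E_0$-semigroups}

\begin{defn}
An \underline{$E_0$-semigroup} of a II$_1$-factor $(M,\tau)$ is a pointwise $\sigma$-weakly continuous semigroup $(\alpha_t)_{t\geq 0}$ of normal unital $*$-endomorphisms with $\alpha_0=\id$.
It is \underline{nontrivial} if $\alpha_t$ is not onto for $t>0$.
It is \underline{extendable} if there is an $E_0$-semigroup of $B(L^2(M))$ which sends $x$ to $\alpha_t(x)$ and $JxJ$ to $J\alpha_t(x)J$ for all $x\in M$.

A semigroup is \underline{cocycle conjugate} to $\alpha$ if it is conjugate to $(\Ad w_t\circ\alpha_t)$ for a strongly continuous family of unitaries in $M$ with $w_{s+t}=w_s\alpha_s(w_t)$.
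\end{defn}

\begin{facts}\label{facts:Arveson}
Let $A_t=\alpha_t(M)'\cap M$.
\be
\item
The semigroup $\alpha$ is extendable if and only if $M=A_t\vee\alpha_t(M)$ for all $t$ \cite{BISS}.
Indeed, the operators which intertwine both actions are the maps $\widehat x\mapsto\xi\alpha_t(x)$ with $\xi\in L^2(A_t)$, and an extension exists exactly when their ranges span $L^2(M)$.
In this case, $M=A_t\otimes\alpha_t(M)$, each $A_t$ is a factor, and $A_{s+t}=A_s\otimes\alpha_s(A_t)$.
The product system of the extension is $(L^2(A_t))_{t>0}$, with product $\xi\alpha_s(\eta)$.
\item
A \underline{unit} is a nonzero Borel family $\xi_t\in L^2(A_t)$ with $\xi_{s+t}=\xi_s\alpha_s(\xi_t)$.
For any two units, $\langle\xi_t,\eta_t\rangle=e^{tc}$ for some $c\in\C$ \cite{Arv}.
The system is of type I if the products of units over partitions of $(0,t)$ are total in $L^2(A_t)$.
It is of type II if it has a unit but is not of type I, and of type III if it has no unit.
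Since $\xi_t=1$ is a unit, type III does not occur here.
\item
A \underline{root} is a Borel family $b_t\in L^2(A_t)\ominus\C$ with $b_{s+t}=b_s+\alpha_s(b_t)$.
Arveson's index, the subscript of the type, is the dimension of the Hilbert space of roots \cite{BLM}.
\item
Every unit of a tensor product of two product systems is a tensor product of units, and the index is additive \cite{Arv}.
\ee
\end{facts}

\begin{lem}\label{lem:Invariant}
Let $\beta_t=\Ad w_t\circ\alpha_t$ and $B_t=\beta_t(M)'\cap M$.
Then $\theta_t=\Ad w_t:A_t\to B_t$ is a trace-preserving isomorphism, and $\theta_{s+t}(x\alpha_s(y))=\theta_s(x)\beta_s(\theta_t(y))$ for $x\in A_s$ and $y\in A_t$.
\end{lem}
\begin{proof}
The first claim is clear.
Since $x$ commutes with $\alpha_s(w_t)$, both sides of the second equal $w_sx\alpha_s(w_tyw_t^*)w_s^*$.
\end{proof}

\subsection{Noises and their first chaos}

A box in $\R^d$ is a product of nonempty open intervals, which may be unbounded.

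\begin{defn}
A \underline{noise} over $\R^d$ is a tracial von Neumann algebra $(M,\tau)$ with a continuous trace-preserving action of $\R^d$, and a subalgebra $M(D)$ for each box $D$, such that:
\begin{enumerate}[(N1)]
\item translation by $x$ carries $M(D)$ onto $M(D+x)$,
\item if a hyperplane cuts $D$ into boxes $D'$ and $D''$, then $M(D)=M(D')\otimes M(D'')$, and
\item $M=M(\R^d)$ is generated by the $M(D)$ with $D$ bounded.
\end{enumerate}
When $M$ is abelian, this is a noise in the sense of probability theory \cite{Tsi}.
\end{defn}

Cut $\R^d$ into slabs $S_1,\dots,S_r$ by finitely many hyperplanes orthogonal to the first axis, and call this partition $\cS$.
Then $L^2(M)=\bigotimes_i L^2(M(S_i))$.
Let $e_i$ be the projection of the $i$-th factor onto $\C\widehat1$.
Following \cite{JP}, we think of $e_i$ as a broken strand and of $1-e_i$ as a dotted strand.
The $2^r$ products of strands are orthogonal projections with sum $1$; in the abelian case, this is the Hoeffding decomposition.
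The projection onto the diagrams with exactly one dotted strand is
\begin{equation}\label{eq:OneDot}
Q_{\cS}=\sum_{i=1}^r(1-e_i)\prod_{j\neq i}e_j=\sum_{i=1}^r\big(E_{M(S_i)}-E_\C\big).
\end{equation}

\begin{defn}
The \underline{first chaos} $H_1$ is the intersection of the ranges of all the $Q_\cS$.
The noise is \underline{black} if $M\neq\C$ and $H_1=(0)$.
\end{defn}

The usual definition of the first chaos requires additivity over all partitions into boxes.
That space is contained in $H_1$, so a noise which is black in our sense is black in the usual sense.

\subsection{Fock space}

We write $\cF(K)$ for the symmetric Fock space of $K$, with exponential vectors $\Exp(f)$ satisfying $\langle\Exp f,\Exp g\rangle=e^{\langle f,g\rangle}$.
The next lemma is known \cite{Ske}, and we include the short proof.

\begin{lem}\label{lem:Total}
If $T\subset K$ is total and contains $0$, then the $\Exp(f)$ for $T$-valued step functions $f$ are total in $\cF(L^2((0,t);K))$.
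\end{lem}
\begin{proof}
The map $\Exp$ is weakly continuous on bounded sets.
Using rapidly oscillating step functions, we see that the closed span contains $\Exp(f)$ for all step functions with values in the convex hull of $T$.
Hence for disjoint intervals $I_j$ and finitely many $k_i\in T$, it contains $\Exp(\sum_{i,j} c_{ij}1_{I_j}k_i)$ for all small $c_{ij}>0$.
By analyticity, it does so for all complex $c_{ij}$, and these functions are dense.
\end{proof}

\section{Poisson algebras and Poisson flows}\label{sec:Poisson}

We now construct the type I examples.
Let $N\neq(0)$ have a normal, faithful, semifinite trace $\Tr$.

\begin{defn}
Let $\cG(N)$ be the group of unitaries $u\in N$ such that $u-1\in pNp$ for some projection $p$ of finite trace.
Set $\chi(u)=e^{\Tr(u-1)}$.
Since $v^*u-1=(u-1)+(v^*-1)+(v^*-1)(u-1)$, we have
\begin{equation}\label{eq:Character}
\chi(v^*u)=\big\langle\chi(u)\Exp(u-1),\chi(v)\Exp(v-1)\big\rangle_{\cF(L^2(N))}.
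\end{equation}
Thus $\chi$ is positive definite, and it is clearly invariant under conjugation.
The \underline{Poisson algebra} $(P(N),\tau)$ is the tracial von Neumann algebra generated by the unitaries $\Gamma(u)$ of the GNS representation of $\chi$.
\end{defn}

\begin{lem}\label{lem:Poisson}
\mbox{}
\be
\item
The map $\Gamma(u)\mapsto\chi(u)\Exp(u-1)$ identifies $L^2(P(N))$ with $\cF(L^2(N))$.
If $p_i\uparrow1$ have finite trace, then the $P(p_iNp_i)$ generate $P(N)$.
\item
For $f\in L^2(N)$, we have $\Gamma(u)\Exp(f)=\chi(u)e^{\Tr((u-1)f)}\Exp(uf+u-1)$.
\item
$P(N_1\oplus N_2)=P(N_1)\otimes P(N_2)$.
\item
If $\Tr(1)<\infty$, then $P(N)\cong\bigoplus_{j\geq0}(N^{\otimes j})^{S_j}$ via $\Gamma(u)\mapsto\bigoplus_j u^{\otimes j}$, where the $j$-th summand has trace $e^{-\Tr(1)}\Tr^{\otimes j}/j!$.
\ee
\end{lem}
\begin{proof}
(1) The map is isometric by \eqref{eq:Character}.
Let $p$ have finite trace.
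The closed span of the images of the $\Gamma(u)$ with $u-1\in pNp$ contains $\Exp(e^{ih}-1)$ for self-adjoint $h\in pNp$.
By analytic continuation, it contains these vectors for all $h\in pNp$, so it contains $\Exp(x)$ for all small $x\in pNp$, and then for all $x\in pNp$.
Both claims follow, since $\bigcup_i p_iNp_i$ is dense in $L^2(N)$.

(2) For $f=v-1$, this is the identity $\Gamma(u)\Gamma(v)=\Gamma(uv)$.
For general $f$, pair both sides with $\Exp(v-1)$, and apply the first case to $u^*$.

(3) The character of $\cG(N_1)\times\cG(N_2)$ is the product of the two characters.

(4) The trace of $\bigoplus_ju^{\otimes j}$ is $\chi(u)$, so we have an embedding.
Replacing $u$ by $zu$ and integrating over $|z|=1$ isolates each $u^{\otimes j}$.
By analytic continuation and polarization, these generate $(N^{\otimes j})^{S_j}$.
\end{proof}

\begin{prop}\label{prop:Factor}
$P(N)$ is a factor if and only if $N$ is properly infinite, and then it is of type {\rm II}$_1$.
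If $N$ is injective, then so is $P(N)$.
\end{prop}
\begin{proof}
If $N$ is not properly infinite, then it has a nonzero central projection $z$ of finite trace.
Then $\Gamma(1-2z)$ is a central unitary with trace $e^{-2\Tr(z)}<1$, so it is not a scalar.

Suppose $N$ is properly infinite, and let $u-1\in pNp$ with $\Tr(p)<\infty$.
There are mutually orthogonal projections $p_i\leq1-p$, for $i\geq1$, each equivalent to $p$.
Conjugating $u$ by a symmetry in $\cG(N)$ which exchanges $p$ and $p_i$, we get $u_i$ with $u_i-1\in p_iNp_i$.
For $i\neq j$ we have $\chi(u_j^*u_i)=|\chi(u)|^2$, so
$$
\Big\|\frac1r\sum_{i=1}^r\Gamma(u_i)-\chi(u)\Big\|_2^2\leq\frac1r.
$$
Hence the center-valued trace of each $\Gamma(u)$ is scalar, and $P(N)$ is a factor.
It is infinite dimensional by Lemma \ref{lem:Poisson} (1).
The last claim follows from parts (1) and (4) of that lemma.
\end{proof}

\begin{defn}
For $N$ properly infinite, the \underline{Poisson flow} $\sigma^N$ is the semigroup of endomorphisms of $P(L^\infty(0,\infty)\otimes N)$ given by $\sigma^N_t(\Gamma(u))=\Gamma(u(\,\cdot\,-t))$.
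Here $L^\infty(0,\infty)$ has the Lebesgue trace, and the translate of $u$ is $1$ on $(0,t)$.
\end{defn}

\begin{cor}\label{cor:Flow}
The Poisson flow is a nontrivial extendable $E_0$-semigroup of type {\rm I}$_\infty$ on a {\rm II}$_1$-factor, which is $R$ if $N$ is injective.
Moreover, $A_t=P(L^\infty(0,t)\otimes N)$, and $A_\infty$ is the whole factor.
\end{cor}
\begin{proof}
On $L^2$, the semigroup is the second quantization of the right shift, so it is continuous.
By Lemma \ref{lem:Poisson} (3) and Proposition \ref{prop:Factor}, the algebra is the tensor product of the II$_1$-factors $P(L^\infty(0,t)\otimes N)$ and $P(L^\infty(t,\infty)\otimes N)$, and the second is the range of $\sigma_t^N$.
The product system is $\cF(L^2((0,t);L^2(N)))$, which is of type I and has index $\dim L^2(N)=\infty$.
An injective II$_1$-factor is isomorphic to $R$ \cite{Con}.
\end{proof}

\section{Classification in type I}\label{sec:TypeI}

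We now prove Theorem \ref{thm:TypeI} by putting an algebra structure on the one-particle space.

\begin{assume}
In this section, $\alpha$ is a nontrivial extendable $E_0$-semigroup of type I on a II$_1$-factor.
\end{assume}

\subsection{Contractive units}

\begin{defn}
Let $\Sigma$ be the set of units $s$ such that every $s_t$ is a contraction in $A_t$.
Since $A_t$ commutes with $\alpha_t(M)$, pointwise products and adjoints of such units are multiplicative.
Products are nonzero by Facts \ref{facts:Arveson} (2), so $\Sigma$ is a unital $*$-semigroup.
Define $\psi$ on $\Sigma$ by $\tau(s_t)=e^{t\psi(s)}$, and note that $\psi(ss')=\psi(s's)$ and $\psi(s^*)=\overline{\psi(s)}$.

For a step function $\bs:(0,t]\to\Sigma$ with value $s^j$ on $(t_{j-1},t_j]$, set
$$
X(\bs)=\prod_j\alpha_{t_{j-1}}\big(s^j_{t_j-t_{j-1}}\big)\in A_t.
$$
This does not depend on the partition.
The map $X$ preserves products and adjoints, and $\tau(X(\bs))=\exp\int_0^t\psi(\bs)$.
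\end{defn}

\begin{lem}\label{lem:Contractive}
The $X(\bs)$ span a weakly dense $*$-subalgebra of $A_t$.
\end{lem}
\begin{proof}
Let $\xi$ be a unit, with polar decomposition $\xi_t=v_t|\xi_t|$.
For $y\in\R$, define $|\xi_t|^{iy}$ to be zero on the kernel of $\xi_t$.
Polar decompositions and imaginary powers respect tensor products, and they are Borel operations.
Hence $t\mapsto v_t|\xi_t|^{iy}$ is in $\Sigma$, and $\xi_t$ is affiliated with the algebra which these partial isometries generate.
So if $B\subset A_t$ is generated by the $X(\bs)$, then $L^2(B)$ contains all products of units.
Since $\alpha$ is of type I, we get $B=A_t$.
\end{proof}

Extend $\psi$ and $s\mapsto s_t$ linearly to the semigroup algebra $\C[\Sigma]$, and let $\cI$ be the ideal of elements whose coefficients sum to zero.
For $a,b\in\cI$, we have
$$
\psi(b^*a)=\lim_{t\downarrow0}t^{-1}\tau(b_t^*a_t).
$$
Thus $\psi(b^*a)$ is a positive semidefinite form on $\cI$.
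Let $\eta:\cI\to K$ be its separated completion.
The same formula shows that left and right multiplication by $s\in\Sigma$ induce contractions $\lambda(s)$ and $\rho(s)$ of $K$, with adjoints $\lambda(s^*)$ and $\rho(s^*)$.
Also, $J\eta(a)=\eta(a^*)$ defines an antiunitary involution of $K$.

\begin{lem}\label{lem:FockPicture}
The map $X(\bs)\mapsto e^{\int\psi(\bs)}\Exp(\eta(\bs-1))$ identifies $L^2(A_t)$ with $\cF(L^2((0,t);K))$.
Under this identification, right multiplication by $X(\bs)$ is
\begin{equation}\label{eq:Right}
\Exp(f)\longmapsto\exp\Big(\int_0^t\psi(\bs)+\langle f,\eta(\bs^*-1)\rangle\Big)\Exp\big(\rho(\bs)f+\eta(\bs-1)\big),
\end{equation}
where the inner product is that of $L^2((0,t);K)$.
Left multiplication is given by the same formula with $\lambda$ in place of $\rho$.
\end{lem}
\begin{proof}
The map is isometric because
$$
\psi(s'^*s)=\psi(s)+\overline{\psi(s')}+\langle\eta(s-1),\eta(s'-1)\rangle,
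$$
and it is onto by Lemma \ref{lem:Total}.
For $f=\eta(\bs'-1)$, Equation \eqref{eq:Right} follows from this identity and from $\eta(s's-1)=\rho(s)\eta(s'-1)+\eta(s-1)$.
For general $f$, pair both sides with $\Exp(\eta(\bs'-1))$, and apply the first case to $\bs^*$.
Left multiplication is treated in the same way.
\end{proof}

\subsection{Recovering the marks}

The next lemma says that there is no Gaussian part.

\begin{lem}\label{lem:NoGaussian}
$\eta(\cI^2)$ is dense in $K$.
\end{lem}
\begin{proof}
The space $K_0=\eta(\cI^2)^\perp$ is $J$-invariant, and all $\lambda(s)$ and $\rho(s)$ act trivially on it.
If $K_0\neq(0)$, choose a nonzero constant function $h:(0,t)\to K_0$ with $Jh=-h$.
Consider the Weyl unitary
$$
U\Exp(f)=\exp\big(-\|h\|^2/2+\langle f,Jh\rangle\big)\Exp(f+h).
$$
We have $\rho(\bs)h=h$, $\langle\rho(\bs)f,Jh\rangle=\langle f,Jh\rangle$, and $\langle\eta(\bs-1),Jh\rangle=\langle h,\eta(\bs^*-1)\rangle$.
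Hence $U$ commutes with the operator \eqref{eq:Right}, and likewise with left multiplication by $X(\bs)$.
By Lemma \ref{lem:Contractive}, $U$ lies in the center of the factor $A_t$.
But $U$ is not a scalar, a contradiction.
\end{proof}

By Lemma \ref{lem:NoGaussian}, $\eta(\cI)$ is a Hilbert algebra.
So $N=\lambda(\cI)''$ has a canonical normal, faithful, semifinite trace $\Tr$, and $K=L^2(N,\Tr)$, with $\eta(a)$ corresponding to $\lambda(a)$ and with $\rho(a)$ acting as right multiplication by $\lambda(a)$ \cite[Part I, Chapters 5--6]{Dix}.

\begin{prop}\label{prop:Identify}
As algebras acting on $\cF(L^2((0,t);K))$, we have $A_t=P(L^\infty(0,t)\otimes N)$.
\end{prop}
\begin{proof}
Write $\Tr_t$ for the trace of $L^\infty(0,t)\otimes N$, and set $c=\lambda(\bs)$.
Then \eqref{eq:Right} becomes
$$
\Exp(f)\longmapsto\exp\Big(\int_0^t\psi(\bs)+\Tr_t(f(c-1))\Big)\Exp(fc+c-1).
$$
Compose this with the operator $\Gamma(u)$ of Lemma \ref{lem:Poisson} (2).
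In either order, the image of $\Exp(f)$ is
$$
\chi(u)\exp\Big(\int_0^t\psi(\bs)+\Tr_t(ufc-f)+\Tr_t((u-1)(c-1))\Big)\Exp(ufc+uc-1).
$$
Here $ufc-f=f(c-1)+(u-1)fc$ is in $L^1$, as it is a sum of products of two elements of $L^2$.
So $\Gamma(u)$ commutes with the right action of $A_t$, and thus $\Gamma(u)\in A_t$.
The vacuum is the trace vector of $A_t$, and it is cyclic for the subalgebra generated by the $\Gamma(u)$.
Hence this subalgebra is $A_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:TypeI}]
Since $A_t$ is a factor other than $\C$, the algebra $N$ is nonzero and properly infinite by Proposition \ref{prop:Factor}.
Its predual is separable because $L^2(A_t)$ is.
The identifications of Lemma \ref{lem:FockPicture} are compatible as $t$ increases, and they carry $\alpha$ to the second quantization of the right shift.
So Proposition \ref{prop:Identify} gives a conjugacy of $\alpha|_{A_\infty}$ with $\sigma^N$.

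We constructed $(N,\Tr)$ from $(\Sigma,\psi)$ alone.
By Lemma \ref{lem:Invariant}, it is a cocycle conjugacy invariant, and it is the same for $\alpha$ and for $\alpha|_{A_\infty}$.
By Corollary \ref{cor:Flow}, it remains to show that for the Poisson flow over $(N_0,\Tr_0)$, the construction returns $(N_0,\Tr_0)$.

Each $u\in\cG(N_0)$, viewed as a constant function on $(0,t)$, gives a unit $s^u\in\Sigma$ with $\psi(s^u)=\Tr_0(u-1)$.
Hence $u-1\mapsto\eta(s^u-1)$ extends to an isometry $L^2(N_0)\to K$.
By Lemmas \ref{lem:Total} and \ref{lem:Poisson} (1), the $X(\bs)$ with values in $\{s^u\}$ are already total in $L^2(A_t)$.
Comparing with Lemma \ref{lem:FockPicture}, we see that the isometry is onto.
It carries left and right multiplication by $u$ to $\lambda(s^u)$ and $\rho(s^u)$.
Thus $N$ contains $N_0$ and commutes with the right action of $N_0$, so $N=N_0$.
Finally, if $\Tr_0(p)<\infty$ and $u=1-2p$, then
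$$
4\Tr(p)=\|\eta(s^u-1)\|^2=4\Tr_0(p).
$$
Every projection is a sum of such projections, so $\Tr=\Tr_0$.
\end{proof}

\section{Twisted limits of Poisson algebras}\label{sec:Twisted}

Fix integers $d\geq1$ and $n\geq0$.
In this section, we construct a noise of II$_1$-factors over $\R^d$ whose first chaos is that of $n$ independent classical Poisson processes.

\subsection{Poisson processes with matrix marks}

\begin{nota}
Let $m>n$.
We write $\Tr$ for the usual trace on matrices and $\tr$ for the normalized one.
\begin{itemize}
\item
$P_m=P(L^\infty(\R^d)\otimes M_m(\C))$, with the trace $\int\Tr$.
For measurable $E\subset\R^d$, we set $P_m(E)=P(L^\infty(E)\otimes M_m(\C))\subset P_m$.
An element is \underline{local} if it lies in $P_m(B)$ for some bounded $B$.
\item
The isometries of $\R^d$ act continuously on $P_m$ by second quantization.
\item
By Lemma \ref{lem:Poisson} (4), for bounded $B$, the algebra $P_m(B)$ consists of all bounded measurable fields $X(\omega)\in\bigotimes_{x\in\omega}M_m(\C)$, where $\omega$ is a Poisson process of intensity $m$ on $B$.
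In this picture,
$$
\tau(X)=\E[\tr X(\omega)]\qquad\text{and}\qquad\Gamma(u)(\omega)=\bigotimes_{x\in\omega}u(x).
$$
The center-valued trace of $P_m(B)$ is $X\mapsto\tr X(\omega)$.
\item
$\cD_m(E)\subset P_m(E)$ is the abelian algebra generated by the $\Gamma(u)$ with $u$ diagonal.
For bounded $E$, it consists of all diagonal fields.
\item
$I(y)\in L^2(P_m)$ is the one-particle vector of $y\in L^2(\R^d;M_m(\C))$, and $\Pi_m$ is the projection onto the space of all $I(y)$.
\item
$\Delta$ is the projection of $M_m(\C)$ onto the span $\C^n$ of the first $n$ diagonal matrix units.
We set $\cK=\{I(y)\mid y\in L^2(\R^d;\C^n)\}$, and $\Theta$ is the projection onto $\cK$.
\end{itemize}
\end{nota}

We will use two standard formulas for a Poisson process of intensity $m$ \cite{LP}:
$$
\E\prod_{x\in\omega}\phi(x)=\exp\Big(m\int(\phi-1)\Big)
\qquad\text{and}\qquad
\E\sum_{x\in\omega}F(x,\omega\setminus\{x\})=m\int\E F(x,\omega)\,dx.
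$$
The second is Mecke's formula.
Pairing with the $\Gamma(u)$, it shows that for bounded $y$ with bounded support,
\begin{equation}\label{eq:OneParticle}
I(y)(\omega)=\sum_{x\in\omega}y(x)_x-\int\Tr y,
\end{equation}
where the subscript indicates the tensor factor.

\begin{lem}\label{lem:Thin}
Let $X\in P_m(B)$ with $B$ bounded, and let $T\subset B$ be measurable.
There is an $X'\in P_m(B\setminus T)$ with $\|X-X'\|_2\leq2\|X\|(m|T|)^{1/2}$.
If $X$ is diagonal, then so is $X'$.
\end{lem}
\begin{proof}
Set $X'(\omega)=X(\omega\setminus T)\otimes1$.
This is well-defined, since $\omega$ misses $T$ with positive probability.
We have $\|X'\|\leq\|X\|$, and $X=X'$ unless $\omega$ meets $T$, which has probability at most $m|T|$.
\end{proof}

\subsection{The twisted embedding}

Let $m'>m>n$ and $\ell>0$.
Let $G$ be the finite group of signed permutation matrices in $M_{m'}(\C)$ whose underlying permutations fix $1,\dots,n$.
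The distance from a fixed point to a Poisson process of intensity $m'$ has a continuous distribution.
So there is a Borel map $h:(0,\infty)\to G$ which carries this distribution to the uniform one.

\begin{defn}
For a point $x$ and a configuration $\omega$, let $\delta=\dist(x,\omega\setminus\{x\})$.
Set $g(x,\omega)=h(\delta)$ if $\delta<\ell$, and set $g(x,\omega)=1$ otherwise.
For $u\in\cG(L^\infty(\R^d)\otimes M_m(\C))$ such that $u-1$ has bounded support, write $\tilde u=u\oplus1_{m'-m}$, and define $\iota\Gamma(u)\in P_{m'}$ by
$$
\iota\Gamma(u)(\omega)=\bigotimes_{x\in\omega}g(x,\omega)\tilde u(x)g(x,\omega)^*.
$$
\end{defn}

\begin{lem}\label{lem:Embedding}
The map $\iota$ extends to a trace-preserving embedding $P_m\to P_{m'}$ which commutes with isometries and satisfies the following.
\be
\item
If $E$ is open and $E'$ is its $\ell$-neighborhood, then $\iota P_m(E)\subset P_{m'}(E')$ and $\iota\cD_m(E)\subset\cD_{m'}(E')$.
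\item
$\iota I(y)=I(y)$ for all $y\in L^2(\R^d;\C^n)$.
\item
For local $X\in P_m$, the function $Z_X(\omega)=\tr(\iota X(\omega))$ satisfies
$$
\|Z_X-\tau(X)\|_2\leq(m/m')^{1/2}\|X\|_2.
$$
\ee
\end{lem}
\begin{proof}
The map $u\mapsto\iota\Gamma(u)$ is a group homomorphism.
Its fiberwise trace is
$$
w_u(\omega)=\prod_{x\in\omega}\Big(1+\frac{\Tr(u(x)-1)}{m'}\Big),
$$
which does not involve $g$.
Since $\E w_u=\chi(u)$, we get a trace-preserving embedding.
It is equivariant because $g$ depends only on distances.

Part (1) holds because $g(x,\omega)$ depends only on the points within distance $\ell$ of $x$, and because $G$ normalizes the diagonal.
Since $G$ commutes with $\C^n$, we have $\iota\Gamma(e^{ity})=\Gamma(e^{ity})$ for bounded self-adjoint $\C^n$-valued $y$ with bounded support.
Differentiating at $t=0$ gives (2).

For (3), define $L:L^2(\R^d;M_m(\C))\to L^2(\R^d)$ by $Ly=\Tr(y)/\sqrt{m'}$, so that $\|L\|=(m/m')^{1/2}<1$.
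Then
$$
\E[w_u\overline{w_v}]=\chi(u)\overline{\chi(v)}\exp\langle L(u-1),L(v-1)\rangle.
$$
Hence $\|Z_X\|_2=\|\cF(L)X\|$, where $\cF(L)=\bigoplus_jL^{\otimes j}$.
Now apply this to $X-\tau(X)$, and note that $\cF(L)$ has norm $\|L\|$ on the orthogonal complement of the vacuum.
\end{proof}

The next lemma is the purpose of the twisting.
By Lemma \ref{lem:Embedding} (2), we may identify the copies of $\cK$ in $L^2(P_m)$ and $L^2(P_{m'})$.

\begin{lem}\label{lem:Scramble}
Fix $m$, $\ell$, and $X\in P_m$.
Then $\|\Pi_{m'}\iota X-\Theta X\|_2\to0$ as $m'\to\infty$.
\end{lem}
\begin{proof}
All the maps involved are contractions on $L^2$, so we may assume $X=\Gamma(u)$, where $z=\tilde u-1$ has bounded support.
Then $\Theta X=\chi(u)I(\Delta z)$.

Let $y$ be bounded with bounded support.
Adding a point to $\omega$ may change $g$ at the other points, but this does not change the traces of their marks.
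So \eqref{eq:OneParticle} and Mecke's formula give
$$
\langle\iota X,I(y)\rangle=\int\E\Big[w_u(\omega)\Tr\big(y(x)^*g(x,\omega)\tilde u(x)g(x,\omega)^*\big)\Big]dx-\chi(u)\int\Tr y^*.
$$
As $\E w_u=\chi(u)$, this means that $\Pi_{m'}\iota X=I(\kappa)$, where
$$
\kappa(x)=\E\big[w_u(\omega)\,g(x,\omega)z(x)g(x,\omega)^*\big].
$$

We estimate $\kappa(x)$ in the Hilbert-Schmidt norm in three steps.
First, by Lemma \ref{lem:Embedding} (3), replacing $w_u$ by $\chi(u)$ changes it by at most $(m/m')^{1/2}\|z(x)\|$.
Second, $g(x,\omega)$ agrees with the uniformly distributed $h(\delta)$ outside an event of probability $e^{-m'v\ell^d}$, where $v$ is the volume of the unit ball.
Third, if $p$ is the unit of $\C^n$, then
$$
\frac1{|G|}\sum_{g\in G}gz(x)g^*=\Delta z(x)+\frac{\Tr((1-p)z(x))}{m'-n}(1-p).
$$
Since $z(x)\in M_m(\C)$, the last term has norm at most $(m/(m'-n))^{1/2}\|z(x)\|$.
Altogether,
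$$
\|\kappa-\chi(u)\Delta z\|_2\leq\Big(2\Big(\frac{m}{m'-n}\Big)^{1/2}+2e^{-m'v\ell^d}\Big)\|z\|_2,
$$
which tends to zero.
\end{proof}

\subsection{The limit noise}

We now choose integers $m_1<m_2<\cdots$ and ranges $\ell_k$.
We write $P^k=P_{m_k}$ and $\cD^k=\cD_{m_k}$, and we identify $P^k$ with its image in $P^{k+1}$ under the twisted embedding of range $\ell_k$.

Let $\cS_i$ be the partition into slabs by the hyperplanes $x_1=a$ with $a\in2^{-i}\Z\cap[-i,i]$.
Let $Q_i^k$ be the projection \eqref{eq:OneDot} for $\cS_i$ and the algebras $P^k(S)$.
On Fock space, $Q_i^k$ is the projection onto the vectors with at least one particle, all of whose particles lie in the same slab.
Almost every configuration has distinct first coordinates, so $Q_i^k\to\Pi_{m_k}$ strongly as $i\to\infty$.

Start with $m_1=n+1$.
Once $m_k$ is chosen, fix a sequence of local elements of $P^k$ which is total in $L^2(P^k)$.
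Let $F_k\subset P^k$ consist of the first $k$ terms of each of the first $k$ sequences.
Choose a ball $B_k$ with $F_k\subset P^k(B_k)$, and a bound $c_k$ for the operator norms in $F_k$.
Then make the following choices, in order.
\begin{enumerate}[(C1)]
\item
Choose $i_k$ such that $\|Q_{i_k}^kX-\Pi_{m_k}X\|_2<1/k$ for all $X\in F_k$.
\item
Choose $\ell_k>0$, with $\ell_k\leq\ell_{k-1}/2$ if $k>1$, such that $m_k\ell_k<1/k$ and $4c_k(m_k|T_k|)^{1/2}<1/k$.
Here $T_k$ is the set of points of $B_k$ at distance at most $2\ell_k$ from a hyperplane of $\cS_{i_k}$.
\item
By Lemma \ref{lem:Scramble}, choose $m_{k+1}>km_k$ such that $\|\Pi_{m_{k+1}}X-\Theta X\|_2<1/k$ for all $X\in F_k$.
\end{enumerate}

\begin{defn}
Let $(M,\tau)$ be the tracial inductive limit of the $P^k$.
Set $r_k=\sum_{j\geq k}\ell_j\leq2\ell_k$.
For an open set $D\subset\R^d$, define
$$
D_k=\{x\mid\dist(x,\R^d\setminus D)>r_k\},\qquad
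M(D)=\bigvee_kP^k(D_k),\qquad
\cD(D)=\bigvee_k\cD^k(D_k).
$$
The $\ell_k$-neighborhood of $D_k$ lies in $D_{k+1}$, so both unions are increasing by Lemma \ref{lem:Embedding} (1).
We write $\cD=\cD(\R^d)$.
\end{defn}

\begin{thm}\label{thm:Limit}
\mbox{}
\be
\item
$M$ and $\cD$ are noises over $\R^d$, and both are covariant under all isometries.
\item
$M(D)\cong R$ for every box $D$.
\item
The first chaos of $M$ is $\cK$.
\ee
\end{thm}
\begin{proof}
(1) The embeddings are equivariant, so the isometries act continuously on $M$ and $\cD$, and they permute the local algebras.
Axiom (N3) holds because a local element of $P^k$ lies in $M(D)$ for a large bounded box $D$.

Suppose a hyperplane cuts $D$ into $D'$ and $D''$.
The sets $D'_k$ and $D''_k$ are disjoint, so $M(D')$ and $M(D'')$ commute, and the trace factorizes on them.
We must show that they generate $M(D)$.

Let $X\in P^k(B)$, where $B\subset D_k$ is bounded and open.
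Let $B^*$ be a ball containing the $r_k$-neighborhood of $B$.
Then $X\in P^j(D_j\cap B^*)$ for all $j\geq k$.
A point of $D_j$ lies in $D'_j\cup D''_j$ unless its distance from the hyperplane is at most $r_j$.
The exceptional points in $B^*$ have volume at most $Cr_j$, where $C$ depends only on $B^*$.
By Lemma \ref{lem:Thin}, the $L^2$-distance from $X$ to $M(D')\otimes M(D'')$ is at most $2\|X\|(Cm_jr_j)^{1/2}$, which tends to zero by (C2).
This proves (N2) for $M$, and the same argument applies to $\cD$.

(2) Let $X\in P^k$ be local, so that it is local in every $P^j$ with $j\geq k$.
For a large ball $B$, the center-valued trace of $X$ in $P^{j+1}(B)$ is the function $Z_X$ of Lemma \ref{lem:Embedding} (3).
It lies in the closed convex hull of the unitary conjugates of $X$, so $X$ and $Z_X$ have the same expectation onto the center $Z(M)$.
Hence
$$
\|E_{Z(M)}X-\tau(X)\|_2\leq(m_j/m_{j+1})^{1/2}\|X\|_2\longrightarrow0,
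$$
and $M$ is a factor.
By (N2), $M(D)$ is a tensor factor of $M$, so it is a factor too.
It is an increasing limit of injective algebras, and it is infinite dimensional since $D_k\neq\emptyset$ for large $k$.
Thus $M(D)\cong R$ \cite{Con}.

(3) Let $y\in L^2(\R^d;\C^n)$, and let $D$ be open.
By Lemma \ref{lem:Embedding} (2), we have $I(1_{D_k}y)\in L^2(P^k(D_k))$ for all $k$, so $I(1_Dy)\in L^2(M(D))$.
Since $I(y)=\sum_SI(1_Sy)$ for any partition into slabs, we get $\cK\subset H_1$.

For the converse, let $Q_i$ be the projection \eqref{eq:OneDot} for $\cS_i$ and the noise $M$.
Take $X\in F_{k-1}\subset F_k$, and let $X'\in P^k(B_k\setminus T_k)$ be given by Lemma \ref{lem:Thin}.
Since $r_k\leq2\ell_k$, we have
$$
X'\in\bigotimes_{S\in\cS_{i_k}}P^k(S_k).
$$
Each $P^k(S_k)$ is contained in both $P^k(S)$ and $M(S)$.
So $E_{P^k(S)}$ and $E_{M(S)}$ agree on this tensor product, where both apply the trace to all the other factors.
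Thus $Q_{i_k}X'=Q^k_{i_k}X'$, and by (C2),
$$
\|Q_{i_k}X-Q_{i_k}^kX\|_2\leq2\|X-X'\|_2<1/k.
$$
Combining this with (C1) at step $k$ and (C3) at step $k-1$ gives $\|Q_{i_k}X-\Theta X\|_2<3/(k-1)$.

Now let $\xi\in H_1$ and $X\in\bigcup_kF_k$.
Then $\langle X,\xi\rangle=\langle Q_{i_k}X,\xi\rangle\to\langle\Theta X,\xi\rangle$.
Since $\bigcup_kF_k$ is total in $L^2(M)$, we conclude that $\xi=\Theta\xi\in\cK$.
\end{proof}

\subsection{Black noise in every dimension}

\begin{proof}[Proof of Theorem \ref{thm:Black}]
Take $n=0$.
By Theorem \ref{thm:Limit}, $M$ is a black noise whose local algebras are isomorphic to $R$.
The abelian noise $\cD$ is not trivial, since it contains $\cD^1(\R^d)$.
For a partition into slabs, we have $\cD=\bigotimes_S\cD(S)$ with $\cD(S)\subset M(S)$, so $E_{M(S)}$ restricts to $E_{\cD(S)}$ on $\cD$.
Hence the first chaos of $\cD$ is contained in that of $M$, which is zero.
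\end{proof}

By rotation invariance, these noises are black in every direction.
The abelian one has the following description, which realizes it on a standard probability space.

\begin{ex}
Let $\Omega_k$ be the space of configurations of a Poisson process of intensity $m_k$ on $\R^d$, whose points have independent uniform colors in $\{1,\dots,m_k\}$.
Define $\Omega_{k+1}\to\Omega_k$ as follows.
Apply the inverse of the permutation underlying $g(x,\omega)$ to the color of each point $x$, and keep the points whose new color is at most $m_k$.
Then $\cD=L^\infty(\varprojlim\Omega_k)$, and the isometries act pointwise.
The $\sigma$-field of a box $D$ is generated by the colored points of level $k$ in $D_k$, for all $k$.
\end{ex}

\section{Extendable semigroups on McDuff factors}\label{sec:McDuff}

We now answer Question \ref{quest:Main}.
Recall that a II$_1$-factor $M$ is McDuff if $M\cong M\otimes R$.
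This holds if and only if $M$ has two central sequences which do not asymptotically commute \cite{McD}.

\begin{prop}\label{prop:McDuff}
A {\rm II}$_1$-factor with a nontrivial extendable $E_0$-semigroup is McDuff.
\end{prop}
\begin{proof}
For every $r$, the factor $A_t$ is a tensor product of $r$ copies of $A_{t/r}\neq\C$.
So it is of type II$_1$, and it contains two anticommuting symmetries.
For a contraction $a\in A_t$ and $x\in M$, we have $\|[a,x]\|_2\leq2\|x-\alpha_t(x)\|_2$.
Letting $t\to0$ gives the two central sequences.
\end{proof}

\begin{prop}\label{prop:TypeII}
For each $0\leq n\leq\infty$, there is an extendable $E_0$-semigroup of type {\rm II}$_n$ on $R$.
\end{prop}
\begin{proof}
Suppose $n<\infty$, and take the noise of Theorem \ref{thm:Limit} with $d=1$.
Translation restricts to an $E_0$-semigroup $\alpha$ of $M(0,\infty)\cong R$.
Since $M(0,\infty)=M(0,t)\otimes M(t,\infty)$, it is nontrivial and extendable, and $A_t=M(0,t)$.

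Let $b$ be a root.
By additivity, each $b_t$ lies in the first chaos.
So $b_t=I(y_t)$ for some $y_t\in L^2((0,t);\C^n)$, and $y_{s+t}=y_s+y_t(\,\cdot\,-s)$.
This says that the $y_t$ are the restrictions of one function on $(0,\infty)$ which is invariant under translation, and hence constant.
Conversely, every constant in $\C^n$ gives a root.
So the index is $n$.
By Theorem \ref{thm:TypeI} and Corollary \ref{cor:Flow}, a nontrivial semigroup of type I has infinite index, so $\alpha$ is of type II$_n$.

For $n=\infty$, tensor the example of type II$_0$ with a Poisson flow on $R$.
By Facts \ref{facts:Arveson} (4), the result has infinite index and is not of type I.
\end{proof}

\begin{ex}\label{ex:Continuum}
For $\gamma>0$, let $N_\gamma$ be $B(\ell^2)$ with the trace $\gamma\Tr$.
By Corollary \ref{cor:Flow}, $\sigma^{N_\gamma}$ is an extendable semigroup of type I$_\infty$ on $R$.
The trace of a minimal projection of $N_\gamma$ is $\gamma$, so by Theorem \ref{thm:TypeI}, no two of these semigroups are cocycle conjugate.
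Their extensions to $B(L^2(R))$ are all cocycle conjugate, since they have the same product system.
\end{ex}

\begin{ex}\label{ex:SelfSimilar}
Replacing $t$ by $\gamma t$ in a Poisson flow amounts to replacing $\Tr$ by $\gamma\Tr$.
The hyperfinite II$_\infty$-factor has automorphisms which scale its trace by any $\gamma>0$.
So its Poisson flow is conjugate to all of its time changes.
\end{ex}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
The McDuff property is necessary by Proposition \ref{prop:McDuff}.
Type III is excluded by Facts \ref{facts:Arveson} (2), and type I$_n$ with $n<\infty$ is excluded by Theorem \ref{thm:TypeI} and Corollary \ref{cor:Flow}.

Conversely, suppose $M\cong M\otimes R$.
If $\alpha$ is a nontrivial extendable semigroup of $R$, then $\id\otimes\alpha$ is a nontrivial extendable semigroup of $M\otimes R$, with the same relative commutants $A_t$.
It has the same type as $\alpha$, and in type I, it has the same invariant $(N,\Tr)$.
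The result now follows from Proposition \ref{prop:TypeII} and Example \ref{ex:Continuum}.
\end{proof}

\end{document}
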